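# The Cheng–Yau conjecture for smoothly bounded pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded pseudoconvex domain in $\mathbb C^n$ with $C^\infty$ boundary has an Einstein Bergman metric if and only if it is biholomorphic to the ball. No finite type, analyticity or symmetry is assumed. If weakly pseudoconvex points exist, we rescale the domain to a Reinhardt model, which is excluded by Yuan's sharp moment inequality.

## 1. Introduction

The Cheng–Yau conjecture asserts that the ball is, up to biholomorphism, the only smoothly bounded pseudoconvex domain whose Bergman metric is Einstein (see [HHL]). For $n=1$ this follows from Lu's theorem [Lu]. For $n\ge2$ it was known for:

- strongly pseudoconvex domains (Fu–Wong [FW], Nemirovski–Shafikov [NS], Huang–Xiao [HX]);
- finite type domains in $\mathbb C^2$ (Savale–Xiao [SX]);
- domains with real-analytic or $h$-extendible boundary (Hsiao–Huang–Li [HHL]);
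- Reinhardt domains (Yuan [Y]).

Jaiswal [J] excluded a class of rotationally symmetric, exponentially flat boundary points. The conjecture remained open in $\mathbb C^2$, and for finite type domains when $n\ge3$. We prove it in full.

**Theorem 1.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with $C^\infty$ boundary. Its Bergman metric is Einstein if and only if $\Omega$ is biholomorphic to the ball.*

For such domains with $n\ge2$, extremal and constant scalar curvature Bergman metrics are Einstein (Ebenfelt–Ganguly [EG]; see also Li–Liu [LL]). So either condition also characterizes the ball.

Write points of $\mathbb C^n$ as $(\xi,\zeta',\omega)\in\mathbb C\times\mathbb C^{n-2}\times\mathbb C$, and put
$$D_a=\{2\operatorname{Im}\omega>|\xi|^{2a}+|\zeta'|^2\},\qquad D_\infty=\{2\operatorname{Im}\omega>|e^\xi|^2+|\zeta'|^2\}.$$
Our main step concerns CR geometry alone. A *model* is a local scaling limit, defined in §2.

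**Theorem 2.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be smoothly bounded and pseudoconvex, but not strongly pseudoconvex. Suppose $\partial\Omega$ is spherical near each strongly pseudoconvex point. Then $D_a$ is a model of $\Omega$ for some $1<a\le\infty$.*

The idea we take from [Y] is that, under torus symmetry, the Bergman invariant satisfies a sharp moment inequality whose equality case is the ball. Theorem 2 produces this symmetry in the limit. To prove it we rescale in spherical charts, at points chosen by a maximum principle in the spirit of Zalcman's lemma [Z].

From now on $n\ge2$, and we pass to subsequences freely.

## 2. Models and the moment inequality

Let $K_\Omega$ be the Bergman kernel on the diagonal. The function $J_\Omega=\det(\partial\bar\partial\log K_\Omega)/K_\Omega$ is a biholomorphic invariant. On the ball it equals $c_n=(n+1)^n\pi^n/n!$.

**Lemma 3** (Yuan). *If $E$ is a bounded Reinhardt domain containing $0$, then $J_E(0)\le c_n$. Equality holds only if $E$ is an ellipsoid up to a null set.*

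*Proof.* Orthogonality of monomials gives $J_E(0)=|E|^{n+1}/\prod_k\int_E|z_k|^2$. After a diagonal scaling, all $n$ moments equal $\frac1n\int_E|z|^2$. Among sets of given volume, only the centered ball minimizes this integral. ∎

Let $D$ be a convex domain containing no complex line. We call $D$ a **model** of $\Omega$ if there are open sets $\Omega_j\subset\Omega$, injective holomorphic maps $\Psi_j:\Omega_j\to\mathbb C^n$, and a set $\Sigma$, either empty or $\{\xi=0\}$, with the following property. For each compact $Q\subset\mathbb C^n\setminus\Sigma$ and all large $j$:

1. $\Psi_j^{-1}(Q)$ is closed in $\Omega$;
2. if $Q\subset D$, then $Q\subset\Psi_j(\Omega_j)$;
3. if $Q\cap\overline D=\emptyset$, then $Q\cap\Psi_j(\Omega_j)=\emptyset$.

**Lemma 4.** *If $\Omega$ is pseudoconvex, $J_\Omega\equiv c_n$, and $D$ is a model of $\Omega$, then $J_D\equiv c_n$.*

*Proof.* Let $K_j$ be $K_\Omega$ transported by $\Psi_j$ as a volume density, and fix $p\in D\setminus\Sigma$. By (2) and the removability of $\Sigma$ for $L^2$ holomorphic functions, $\limsup K_j(p)\le K_D(p)$.

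Let $D'\supset\overline D$ be a dilate of $D$ about $p$. There are affine coordinates $l_1,\dots,l_n$ with $\operatorname{Re}l_k\ge1$ on $D'$. Put $\phi=-2\sum\log|l_k|-C$, adding $\log|\xi|$ if $\Sigma\ne\emptyset$. For large $C$ we have $\phi\le-1$ on $D'$, and $\phi\to-\infty$ at infinity and at $\Sigma$.

Fix a large $N$. Define $v=\max(\phi\circ\Psi_j,-N)$ on $\Psi_j^{-1}(D')$ and $v=-N$ elsewhere. By (1) and (3), $v$ is plurisubharmonic on $\Omega$ for large $j$. Thus $\psi=-\log(-v)$ satisfies $i\partial\psi\wedge\bar\partial\psi\le i\partial\bar\partial\psi$. For such $\psi$, the Donnelly–Fefferman estimate (see [B]) solves $\bar\partial e=\beta$, for $\bar\partial$-closed $\beta$, with $\int|e|^2\le4\int|\beta|^2_{i\partial\bar\partial\psi}$.

Let $f$ be an $L^2$ holomorphic $n$-form on $D'$. Let $\chi$ be a cutoff equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. The estimate corrects $\chi(-\psi/\log N)\Psi_j^*f$ to a holomorphic form on $\Omega$, with $L^2$ error at most $C\|f\|/\log N$. The error is holomorphic on a fixed neighborhood of $p$, so it is also small at $p$. Letting $N\to\infty$ gives $\liminf K_j(p)\ge K_{D'}(p)$.

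Hence $K_j\to K_D$ on $D\setminus\Sigma$. Montel's theorem for the polarized kernels gives convergence of all derivatives. ∎

*Proof of Theorem 1, assuming Theorem 2.* The ball is Bergman–Einstein. Conversely, if $\Omega$ is Bergman–Einstein, Hsiao–Huang–Li show that $J_\Omega\equiv c_n$ and that $\partial\Omega$ is spherical near every strongly pseudoconvex point ([HHL, Theorem 2.9 and Lemma 3.2], numbered as in [Y]).

Suppose $\Omega$ is not strongly pseudoconvex. Then $J_{D_a}\equiv c_n$ for some $a>1$. For finite $a$, the domain $D_a$ is biholomorphic to $\{|z_1|^{2a}+|z_2|^2+\dots+|z_n|^2<1\}$, contradicting Lemma 3. For $a=\infty$, the maps $\xi\mapsto\xi/j$ show that
$$\{\operatorname{Re}\xi<0,\ 2\operatorname{Im}\omega>|\zeta'|^2\}\cong\mathbb B^1\times\mathbb B^{n-1}$$
is a model of $D_\infty$, contradicting Lemmas 3 and 4. So $\Omega$ is strongly pseudoconvex, and it is biholomorphic to the ball by [FW, NS, HX]. ∎

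The rest of the paper proves Theorem 2.

## 3. Boundary estimates

Let $M=\partial\Omega$, and let $U\subset M$ be the strongly pseudoconvex part. Choose a defining function $r$ with $\sum|r_k|^2=1$ on $M$. Put $\theta=-i\partial r|_M$, and let $h$ be the Levi form, with Euclidean eigenvalues $\lambda_1\le\dots\le\lambda_{n-1}$. Set
$$\lambda=\lambda_1\cdots\lambda_{n-1},\qquad\ell=-\log\lambda.$$
*Horizontal* means tangent to $\ker\theta$. We write $B(q,R)$ for the ball in $U$ defined by the $h$-length of horizontal curves, and $Z:M\to\mathbb C^n$ for the inclusion.

We use the interpolation inequality on an interval of length $l$:
$$l^p\sup|F^{(p)}|\le C_k\big(\sup|F|+l^k\sup|F^{(k)}|\big),\qquad p\le k.\tag{1}$$
Glaeser's inequality $|dF|^2\le CF$ for smooth $F\ge0$, applied to $h(X,\bar X)$, gives
$$|\partial^kh|_h+|\partial^k\ell|\le C_k\lambda_1^{-k/2}\qquad(k\ge1).\tag{2}$$
Here $\partial^k$ denotes coordinate derivatives on $M$. For $k\ge2$ the bound on $h$ is immediate, and the bound on $\ell$ follows by differentiating $\log\det h$.

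**Patches.** A patch centered at a point of $M$ has unitary affine coordinates $(z,w)$, $u=\operatorname{Re}w$, in which $\Omega=\{\operatorname{Im}w>\varphi(z,u)\}$ and $d\varphi(0)=0$. Let $L_k\in T^{1,0}M$ satisfy $L_kz_l=\delta_{kl}$. Let $T$ be the multiple of $\partial_u$ with $\theta(T)=1$. Put $\tau=Tw$, so that $|\tau|\ge1$ and $\tau(0)=1$. With $\alpha=-\iota_Td\theta$ we have
$$[L_k,L_l]=0,\qquad[\bar L_l,L_k]=ih_{k\bar l}T,\qquad[T,L_k]=\alpha(L_k)T.\tag{3}$$
From $d\alpha=-\mathcal L_Td\theta$ we get (compare Boas–Straube [BS])
$$d\alpha(L_k,L_l)=0,\qquad d\alpha(L_k,\bar L_l)=-iTh_{k\bar l}.\tag{4}$$
We also fix a global smooth field $T_0$ with $\theta(T_0)=1$ and put $\alpha_0=-\iota_{T_0}d\theta$. Since $T-T_0$ is horizontal, $|\alpha-\alpha_0|_h\le C$.

**The projective structure.** Let $\mathbb H=\{x=(\zeta,\omega):2\operatorname{Im}\omega=|\zeta|^2\}$, with
$$t=\operatorname{Re}\omega,\qquad\theta_0=dt+\operatorname{Im}(\bar\zeta\cdot d\zeta),\qquad E_k=\partial_{\zeta_k}+\tfrac i2\bar\zeta_k\partial_t.$$
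Write $\hat x=(1,x)\in\mathbb C^{n+1}$. Local CR diffeomorphisms of $\mathbb H$ are projective, given by $SU(n,1)$ [CM].

A CR function $F$ on $M$ has CR derivatives $\partial_kF$, defined by $dF=\sum\partial_kF\,dZ_k$. For a local CR diffeomorphism $f$ from $U$ to $\mathbb H$, put
$$P=\det f',\qquad G=P^{-1/(n+1)}\hat f,\qquad\mathcal F=(G,\partial_1G,\dots,\partial_nG),\qquad S_k=\mathcal F^{-1}\partial_k\mathcal F.$$
Then $\det\mathcal F=1$. Changing $f$ multiplies $\mathcal F$ on the left by a constant matrix. So $S=(S_1,\dots,S_n)$ is a globally defined CR function on $U$.

**Lemma 5.** *There is an $N_0$, independent of $k$, such that $|\partial^kS|\le C_k\lambda_1^{-N_0-k/2}$. Also $|L_l\ell|\le C(1+|S|)$.*

*Proof.* Extend $f=(\zeta,\omega)$ almost analytically, and put $\rho=|P|^{-2/(n+1)}(|\zeta|^2-2\operatorname{Im}\omega)$. This is a Hermitian form $G^*\mathbb JG$. To infinite order along $U$, its bordered complex Hessian is $\mathcal H=\mathcal F^*\mathbb J\mathcal F$. Hence $\rho$ solves Fefferman's equation $-\det\mathcal H=1$, and $\partial_k\mathcal H=\mathcal HS_k$.

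Fefferman's recursion [F] determines $\rho$ modulo $r^{n+2}$. It gives $r\lambda^{-1/(n+1)}$ times a smooth function divided by a power of $\lambda$, where $\lambda$ is extended as minus the bordered Hessian determinant of $r$. Since $S$ involves only three derivatives of $\rho$, it is a smooth function on $M$ divided by a power of $\lambda$. The first estimate now follows from (2).

On $U$ we have
$$\rho_l=\lambda^{-1/(n+1)}r_l,\qquad\rho_{kl}=\sum_p(S_k)^p_l\,\rho_p.\tag{5}$$
Differentiating the first identity tangentially and using the second gives the other estimate. ∎

## 4. Anisotropic degeneration

**Lemma 6.** *(a) Some smooth horizontal arc has one endpoint in $M\setminus U$ and otherwise lies in $U$.*

*(b) If $n\ge3$, there is a sequence in $U$ along which $\lambda_1\to0$ and $\lambda_2>\lambda_1^{2/3}$.*

*Proof.* Let $x_*$ maximize $|Z|$ on $M\setminus U$, and put $d=|Z|^2-|x_*|^2$. For a constant linear combination $X$ of the $L_k$, (3) gives
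$$(X\bar X+\bar XX)d=2|X|^2+O(h(X,\bar X)).\tag{6}$$
Take $X$ Levi-null at $x_*$. Along an integral curve of one of $\pm\operatorname{Re}X$, $\pm\operatorname{Im}X$, we get $d\ge cs^2$ at small times $s>0$. This proves (a).

Suppose (b) fails. Let $F$ be an entry of $S$. For $\epsilon>0$, let $q$ maximize $|F|^4(d-\epsilon)$ on the compact set $\{d\ge\epsilon\}\subset U$. We claim the maximum is bounded independently of $\epsilon$.

Otherwise $|F(q)|\to\infty$ along a sequence, so $\lambda_1(q)\to0$. Put $e=d(q)-\epsilon$ and $l=\min(e,\lambda_1(q)^{3/5})$. Within Euclidean distance $cl$ of $q$ we have $|F|\le2|F(q)|$. Lemma 5 and (1), with $k$ large, give $|d\log F(q)|\le C/l$.

Choose a unit vector $X$ in the span of the two lowest Levi eigenvectors at $q$, with $Xd=0$. Since $F$ is CR,
$$(X\bar X+\bar XX)\log|F|=\operatorname{Re}\,[\bar X,X]\log F=O(\lambda_2/l).$$
The second derivative test and (6) give $1/e\le C\lambda_2/l$. This is impossible when $\lambda_2\le\lambda_1^{2/3}\to0$, and the claim follows.

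Thus $|S|\le Cd^{-1/4}\le Cs^{-1/2}$ on the arc from (a). By Lemma 5, $\ell$ is bounded on that arc, contradicting $\lambda(x_*)=0$. ∎

## 5. Heisenberg charts

Fix a patch. A **chart of size $R$** is a local CR diffeomorphism $g$ from a domain in $\mathbb H$ into the part of $U$ in the patch. It need not be injective. Define $b$, $\tilde T$ and $Y$ by
$$g^*\theta=R^2b\,\theta_0,\qquad\tilde T=R^2g^*T,\qquad g'Y=R^2\partial_w.$$
The field $Y$ has CR coefficients, $\tilde T=\tau(g)Y$ on CR functions, and $\theta_0(\tilde T)=1/b$.

A sequence of charts on a common domain, of sizes $R=R_j\to0$, is **controlled** if $b^{\pm1}$, $R^2/\lambda_1(g)$ and $\|Y\|_{C^2}$ are uniformly bounded. We often suppress $j$.

**Lemma 7.** *In a controlled sequence, $g$, $b$, $Y$ and $\tilde T$ are bounded in $C^\infty_{\rm loc}$.*

*Proof.* We have $|E_kg|\le C$ and $\tilde Tg=O(R^2)$, with $\tilde T$ uniformly transversal. So $g$, and hence $\tilde T$ and $b$, are bounded in $C^1$.

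Form $\mathcal F$ from $f=g^{-1}$, and put $\mathbb A=R^2(\partial_w\mathcal F)\mathcal F^{-1}$. Then $\mathbb A\hat x=\hat Y$ and $\mathbb A\,d\hat x=d\hat Y$, where $\hat Y=(0,Y)-\frac{\operatorname{div}Y}{n+1}\hat x$. So $\mathbb A$ is a bounded CR matrix, and $Y$ is linear in $\mathbb A$ with polynomial coefficients. Moreover $\mathcal F^{\pm1}=O(R^{-C})$, by $f'=O(R^{-2})$, (2) and the identity $\lambda=|P|^2(R^2b)^{n+1}$.

Along an orbit of $\tilde T$ of fixed short length, put $\mathcal M(s)=\mathcal F(s)\mathcal F(0)^{-1}$. Since $\mathcal M'=\tau\mathbb A\mathcal M$, both $\mathcal M^{\pm1}$ are bounded. Hence so is
$$\mathbb B=\mathcal M^{-1}\mathbb A\mathcal M=R^2\mathcal F(0)\,S_n(g(s))\,\mathcal F(0)^{-1}.$$
Lemma 5 gives $|\mathbb B^{(k)}|\le C_kR^{k-C}$, with $C$ independent of $k$. By (1), every derivative of $\mathbb B$ is bounded. Since $\mathcal M'=\tau\mathcal M\mathbb B$, all the CR functions $\mathbb A_k=Y^k\mathbb A$ are locally bounded.

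The system $(\bar E_1,\dots,\bar E_{n-1},\tilde T)$ has uniformly injective symbol and Lipschitz coefficients, and
$$\bar E_l\mathbb A_k=0,\qquad\tilde T\mathbb A_k=\tau(g)\mathbb A_{k+1},\qquad\bar E_lg=0,\qquad\tilde Tg=(0,R^2\tau(g)).$$
Interior $W^{1,p}$ estimates give Hölder bounds. If $g$ and all $\mathbb A_k$ are bounded in $C^{l,1/2}$, so are the coefficients, and Schauder estimates give bounds in $C^{l+1,1/2}$. Induction finishes the proof. ∎

Call a sequence **negligible**, written $\approx0$, if it is bounded in $C^\infty_{\rm loc}$ and is $O(R^c)$ for some $c>0$. By (1), its derivatives are negligible too.

We next need an algebraic fact. The finite-rank argument is in the spirit of Umehara [Um].

**Lemma 8.** *Let $\mathbb F=\mathbb K(i)$, where $\mathbb K\supset\mathbb R$ is real closed. Let $\mathbb V\in\mathfrak{su}(n,1)$ have entries in $\mathbb F$, with associated projective vector field $V$. Suppose that for each $x$ in a nonempty open subset of $\mathbb H$ we have $V(x)\ne0$, and that there exist, over $\mathbb F$:*

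- *a real polynomial $\psi(\xi,\bar\xi)\ne0$ without pure terms;*
- *a formal holomorphic map $\sigma(\xi,w)$ of $\{\operatorname{Im}w=\psi\}$ into $\mathbb H$, with $\sigma(0)=x$ and $\partial_w\sigma=V(\sigma)$.*

*Then $\mathbb V^2=0$.*

*Proof.* Let $\mathcal R=\mathbb F[[\xi]]\otimes\mathbb F[[\bar\xi]]$ be the algebraic tensor product. We claim the series $e^{c\psi}$, $c\in\mathbb F$, are linearly independent over $\mathcal R$.

Otherwise take a shortest relation, divide by its first term, and differentiate. This gives $A=e^{c\psi}B$ with $c\ne0$ and nonzero $A,B\in\mathcal R$. Some monic differential operator $\mathcal L$ in $\xi$, of order $d\ge1$ and with coefficients in $\mathbb F((\xi))$, annihilates $A$. Write $B=\sum B_k\beta_k(\bar\xi)$ with $0\ne B_k\in\mathbb F[[\xi]][\bar\xi]$ and the $\beta_k$ independent over $\mathbb F[\bar\xi]$. Then $e^{-c\psi}\mathcal L(e^{c\psi}B_k)=0$. But the term $(c\psi_\xi)^dB_k$ has higher degree in $\bar\xi$ than all the others. This proves the claim.

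Up to a scalar factor, $\hat\sigma=e^{w\mathbb V}N(\xi)$ with $N(0)=\hat x$. Therefore $\langle e^{2i\psi\mathbb V}N,N\rangle=0$. Decompose this using the spectral projections $\pi_\mu$ of $\mathbb V$. The coefficient of each $e^{2i\mu\psi}$ lies in $\mathcal R$, so it vanishes. In particular $\langle\pi_\mu\hat x,\hat x\rangle=0$. A sesquilinear form vanishing on an open piece of the null cone is a multiple of $\langle\,,\rangle$. So $\pi_\mu$ is scalar, and $\mathbb V$ is nilpotent.

If $\mathbb V^2\ne0$, then $V$ is conjugate to a horizontal Heisenberg translation. This standard classification holds over $\mathbb K$ by Tarski's principle. The base point remains finite because $V(x)\ne0$. After a quadratic change of $\omega$, we have $V=i\partial_{\zeta_1}$, and $\mathbb H$ becomes
$$2(\operatorname{Re}\zeta_1)^2=2\operatorname{Im}\omega-|\zeta'|^2.$$
The components $\zeta'\circ\sigma$ and $\omega\circ\sigma$ depend only on $\xi$. Also
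$$H:=\operatorname{Re}\zeta_1\circ\sigma=-\psi+k(\xi)+\overline{k(\xi)}$$
for a series $k=\sum k_p\xi^p$. By the equation of $\mathbb H$, the coefficient of $|\xi|^{2p}$ in $H^2$ is $\le0$ for all $p\ge1$. For large $p$ it equals $2|k_p|^2$, so $H$ is a polynomial, of some degree $e\ge2$. But then the coefficient of $|\xi|^{2e}$ is $\sum_{p+q=e}|H_{pq}|^2>0$, a contradiction. ∎

Call a controlled sequence **flat** if
$$b\tilde T\approx\partial_t,\qquad d\log b\approx g^*\alpha_0.\tag{7}$$
Let $\mathcal B$ be the Euclidean unit ball in the coordinates $(\zeta,t)$.

**Lemma 9.** *Suppose a controlled sequence on $\mathcal B$ satisfies $\lambda_{n-1}(g)\ge R^{2-c}$ for some $c>0$. After composition with a convergent sequence of projective automorphisms fixing $0$, a subsequence is flat near $0$, with $b(0)=1$. The neighborhood depends only on the bounds.*

*Proof.* By (2) and (4), $d(g^*\alpha)=O(R)$. So $g^*\alpha_0\approx g^*\alpha\approx d\phi$ for a real $\phi$ with $\phi(0)=0$. By (3), $[e^\phi\tilde T,E_k]$ lies in $T^{1,0}\mathbb H$ up to a negligible error. The equations for an infinitesimal CR automorphism prolong to a flat connection, whose parallel sections form $\mathfrak{su}(n,1)$. Integrating along rays gives
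$$e^\phi\tilde T\approx V_j\quad\text{on }\tfrac12\mathcal B,$$
where $V_j$ is the field of a bounded sequence $\mathbb V_j\in\mathfrak{su}(n,1)$.

Fix $x\in\frac14\mathcal B$. Slice $M$ by the plane $z=z(g(x))+\xi e$, where $e$ is a unit vector corresponding to the largest Levi eigenvalue. Subtract a bounded polynomial in $\xi$ from $w$ and divide by $\tau(g(x))$, as in [C]. The slice becomes
$$\operatorname{Im}w=\sum_{p,q\ge1,\ p+q\le N}c_{pq}\xi^p\bar\xi^q+O\big(|\xi|^{N+1}+|u|(|\xi|+|u|)\big),\qquad c_{11}\gtrsim R^{2-c}.$$
Choose $\epsilon$ with $\max|c_{pq}|\epsilon^{p+q}=R^2$. Then $\epsilon\lesssim R^{c/2}$. Rescale $\xi$ by $\epsilon$ and $w$ by $R^2e^{\phi(x)}$. For $N>4/c$ the slice becomes $\operatorname{Im}w\approx\psi_j$, where $\psi_j$ has degree at most $N$, has no pure terms, and has norm comparable to $1$.

Lift the rescaled slice through $g$ to a CR map $\sigma_j$ with $\sigma_j(0)=x$. The rescaled horizontal fields have $h$-length $O(R)$, and the rescaled $\partial_u$ is a bounded multiple of $R^2T$. So $\sigma_j$ exists and is uniformly Lipschitz on a fixed neighborhood of $0$. Also $\partial_u\sigma_j$ is $\tilde T(\sigma_j)$ times a function $\approx e^{\phi(x)}$. Together with the CR equation this is an elliptic system, so $\sigma_j$ is bounded in $C^\infty_{\rm loc}$. Since $d(g\circ\sigma_j)\approx0$, we get $\phi\circ\sigma_j\approx\phi(x)$, and therefore $\partial_u\sigma_j\approx V_j(\sigma_j)$.

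Fix a nonprincipal ultrafilter. In the ultrapower of $\mathbb R$, the elements bounded by $R^{-\delta}$ for every $\delta>0$ form a convex valuation ring. Its maximal ideal consists of the elements bounded by some positive power of $R$. Its residue field $\mathbb K$ is real closed. The Taylor series of $\psi_j$ and $\sigma_j$ satisfy the hypotheses of Lemma 8 over $\mathbb K(i)$, for every $x\in\frac14\mathcal B$. Hence $\mathbb V_j^2\approx0$ along a subsequence.

By Łojasiewicz's inequality, a negligible change makes $\mathbb V_j^2=0$. A square-zero element that is positively transversal at $0$ is conjugate to $\partial_t$. The bounds and the uniform transversality allow the conjugating maps to be chosen bounded and fixing $0$. Then $e^\phi\tilde T\approx\partial_t$, so $b\approx e^\phi$. A negligible dilation gives $b(0)=1$. ∎

**Continuation.** Call a flat sequence **rigid** if $dg\to0$ and $b\to1$. Suppose two rigid sequences of the same size take a common value at convergent points. Their transition maps $\gamma_j$ are projective, with $\gamma_j^*\theta_0=(b/b'\circ\gamma_j)\theta_0$.

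A projective automorphism is determined, up to a rotation, by the image of a point and the 1-jet of this factor there. The factor tends to $1$ and its horizontal derivatives tend to $0$. This bounds $d\gamma_j$, so its vertical derivative tends to $0$ as well. Thus $\gamma_j$ subconverges to a *rigid motion*, meaning a Heisenberg translation composed with a unitary rotation.

Consequently a rigid sequence continues along any path, provided each point reached is the center of a rigid sequence of locally uniform radius. By monodromy, it then continues to an exhaustion of any simply connected region with this property.

**Lemma 10.** *Fix $c>0$. Suppose $R_j\to0$, the ball $B(q_j,R_j)$ lies in the patch, and on this ball $\lambda_1\ge R_j^2$ and $\lambda_{n-1}\ge R_j^{2-c}$. Then a subsequence admits flat charts of size $R_j$ with $g_j(0)=q_j$ and $b(0)=1$, on a neighborhood of $0$ depending only on $c$ and the patch.*

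*Proof.* Let $\varrho(q)$ be the supremum of the sizes $\le R_j$ of charts on $\mathcal B$ with $g(0)=q$, $\frac12\le b\le2$ and $\|Y\|_{C^2}\le2$. Heisenberg dilations show that $\varrho$ is locally bounded below on $U$. By Lemma 9, it suffices to exclude sequences with $\varrho(q_j)/R_j\to0$.

Given such a sequence, put $A_j=(R_j/\varrho(q_j))^{1/2}$. Start at $q_j$. Whenever a point within distance $A_j\varrho$ has less than half the current value of $\varrho$, move to it. The total distance travelled is $o(R_j)$, so the process stops at some $q_j'$. With $\varrho_j=\varrho(q_j')$, we have $\varrho\ge\varrho_j/2$ on $B(q_j',A_j\varrho_j)$.

Lemma 9 gives flat charts of size $\varrho_j$ and uniform radius at all these points. They are rigid because $\varrho_j^2/\lambda_1\to0$. So the charts at $q_j'$ continue to an exhaustion of $\mathbb H$, with $b\to1$ and $Y$ tending to a constant field $\tau^{-1}\partial_\omega$. Dilating by $2$ gives $\varrho(q_j')\ge2\varrho_j$, a contradiction. ∎

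## 6. Choosing the base points

For $1\le k\le n-1$, let $\eta_k=\Lambda^k\partial_bZ$, a vector-valued $(k,0)$-form on $U$. We take norms using $h$, so $|\eta_k|^2$ is the $k$-th elementary symmetric function of the numbers $1/\lambda_l$.

Let $\nabla$ be the Tanaka–Webster connection of $\theta$. On $(1,0)$-forms, define a derivative in the $(1,0)$ directions by
$$\mathsf D_k\beta_l=\nabla_k\beta_l+(\alpha_0)_k\beta_l+(\alpha_0)_l\beta_k,$$
and extend it as a derivation. In a chart, $\nabla_k\beta_l=E_k\beta_l-(\log b)_k\beta_l-(\log b)_l\beta_k$ (see [GG]). So by (7), $\mathsf D_k\approx E_k$ in flat charts. Put
$$m^2=|\eta_1|^2+\sum_{k=1}^{n-1}\frac{|\mathsf D\eta_k|^2}{|\eta_k|^2},\qquad u_k=\log|\eta_k|^2,\qquad u_0=\log m^2+\sum_{k=1}^{n-1}u_k,$$
and $\mathbf u=(u_0,\dots,u_{n-1})$. Then $u_{n-1}=\ell$ and $m\le C\lambda^{-C}$.

For CR functions, $\nabla_{\bar l}\nabla_kF=ih_{k\bar l}T_\theta F$. The Reeb field $T_\theta$ differs from $T_0$ by a horizontal field of norm $O(|\alpha_0|_h)=O(|\eta_1|)$. It follows that
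$$|\partial_bu_k|\le Cm\qquad(1\le k\le n-1).\tag{8}$$

In this section and the next we assume
$$\limsup_{\ell\to\infty}\frac{\log m^2}{\ell}>\frac1{n-1}.\tag{$*$}$$
This always holds for $n\ge3$: along the sequence of Lemma 6(b), $\lambda\ge\lambda_1^{1+2(n-2)/3}$, while $m^2\ge1/\lambda_1$.

**Step 1: selection.** Let $s=\limsup_{\ell\to\infty}|\mathbf u|/\ell<\infty$. Let $A$ be a large constant, fixed in Step 4, and let $\delta_j\downarrow0$. Choose $p_j\in U$ with $N_j=\ell(p_j)\to\infty$ so fast that
$$|\mathbf u(p_j)|\ge(s-\delta_j/4)N_j,\qquad|\mathbf u|+A|Z|^2\le(s+\delta_j)\ell+\delta_jN_j/4\ \text{ on }U.$$
Set
$$\Theta_j=|\mathbf u|-(s-2\delta_j)\ell-\delta_j\ell^2/N_j+A|Z|^2.$$
Then $\Theta_j(p_j)\ge\frac34\delta_jN_j$ and $\Theta_j\le\delta_j(3\ell-\ell^2/N_j+N_j/4)$. So $\Theta_j$ attains its maximum at a point $q_j$ with $N_j/6\le\ell(q_j)\le3N_j$, and $|\mathbf u|/\ell\to s$ along $q_j$.

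We may assume that $q_j$ converges, and we center the patch at its limit. We may also assume that $\mathbf u/\ell\to\mathbf y=(y_k)$ and $\log m^2/\ell\to y$ along $q_j$.

The corresponding limits along any sequence with $\ell\to\infty$ satisfy $k/(n-1)\le y_k\le ky_1\le ky$ for $k\ge1$. So $|\mathbf y|$ equals the lower bound given by these inequalities exactly when $y=1/(n-1)$. Since our $|\mathbf y|=s$ is maximal, $(*)$ gives
$$y>\frac1{n-1},\qquad0<y_1\le y.\tag{9}$$

**Step 2: charts.** Let $q=q_j$, or more generally let $\mathbf u(q)=\mathbf u(q_j)+O(1)$ and $\Theta_j(q)\ge\max\Theta_j-1$. Put $R=1/m(q)$.

Consider a horizontal path from $q$, of length at most $cR$, on which $m\le C_1/R$. By (8), the functions $u_1,\dots,u_{n-1}$ and $|Z|^2$ vary by $O(cC_1)$ along it. The norm is convex and $u_0/|\mathbf u|\ge n^{-1/2}$, so near-maximality gives $\log(Rm)\le C(1+cC_1)$. Choose $C_1$ large and then $c\le1/C_1$ small. By continuity, $m\le C_1/R$ on all of $B(q,cR)$.

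On this ball, $\lambda_1\ge(cR)^2$ and $\lambda_{n-1}\ge\lambda^{1/(n-1)}=R^{2/((n-1)y)+o(1)}$. By (9), Lemma 10 applies. We obtain flat charts of size $R$ centered at $q$, on which $u_1,\dots,u_{n-1}$ have bounded oscillation.

**Step 3: almost holomorphic tensors.** Put $\Phi_k=\Lambda^kg'/(R^k|\eta_k(q)|)$. This is a vector of $k$-forms in $d\zeta,d\omega$ with CR coefficients. Let $F_k$ be the array of its components in the frame $E_l$. Then
$$u_k-u_k(q)=\log|F_k|^2-k\log b,\tag{10}$$
so $|F_k|\asymp1$.

Since $g'Y=R^2\partial_w$, we have $\mathcal L_Y\Phi_k=0$ and $\iota_Y\Phi_k=O(R)$. So $\Phi_k$ is bounded and satisfies a linear elliptic system as in Lemma 7. It is therefore bounded in $C^\infty_{\rm loc}$. By (7), $Y\approx(\tau b)^{-1}\partial_\omega$, and the same two identities give $\iota_{\partial_\omega}\Phi_k\approx0$ and $\partial_t\Phi_k\approx0$. With $\varepsilon=R|\eta_1(q)|\le1$, we obtain
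$$\partial_tF_k\approx0,\qquad\partial_{\bar\zeta}F_k\approx0,\qquad\partial_\zeta g\approx\varepsilon F_1,\qquad\partial_{\bar\zeta}g\approx0,$$
$$R^2m^2\approx b^{-1}\Big(\varepsilon^2|F_1|^2+\sum_k|\partial_\zeta F_k|^2/|F_k|^2\Big).\tag{11}$$

**Step 4: the maximum principle.** Take $q=q_j$, and evaluate $\Delta=\sum\partial_{\zeta_l}\partial_{\bar\zeta_l}$ at $0$. The following estimates hold up to $O(R^c)$, with constants depending only on $M$.

By (7), $\Delta\log b=O(\varepsilon^2)$. Also $\Delta|Z|^2=\varepsilon^2$. By (10) and (11), each $e^{u_k-u_k(q)}$, including $k=0$, is a power of $b$ times the squared norm of an almost holomorphic vector. Hence $\Delta u_k\ge-C\varepsilon^2$. Finally, $|F_{n-1}|$ is the modulus of its $dz_1\wedge\dots\wedge dz_{n-1}$ component times a smooth positive function of $g$. Hence $\Delta\ell=O(\varepsilon^2)$.

Let $\Pi$ be the projection of $\mathbb C^n$ orthogonal to $\mathbf u(q_j)$. Then
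$$0\ge\Delta\Theta_j\ge(A-C)\varepsilon^2+\frac{|\Pi\,\partial\mathbf u|^2}{|\mathbf u|}-\frac{2\delta_j}{N_j}|\partial\ell|^2-O(R^c),$$
where $C$ depends only on $M$ and $s$. Fix $A>C$. Since $N_jR^c\to0$, we conclude that
$$\varepsilon\to0,\qquad\partial u_k(0)-y_k\,\partial\ell(0)\to0.\tag{12}$$
In particular, the charts are rigid.

**Step 5: the limit.** Keep the names $F_k$ and $u_k$ for the limits of $F_k$ and $u_k-u_k(q_j)$. The $F_k$ are holomorphic in $\zeta$, the $u_k$ are plurisubharmonic, and $\ell=u_{n-1}$ is pluriharmonic.

The limit of $\Theta_j-\Theta_j(q_j)$ is $s^{-1}\mathbf y\cdot\mathbf u-s\ell$. It has a maximum at $0$, so it vanishes identically, and every $u_k$ is pluriharmonic.

A holomorphic vector with pluriharmonic log-norm has constant direction. Hence $F_k=e^{f_k}F_k(0)$ with $f_k(0)=0$. Applying the same fact to $u_0$ gives $\partial f_k=e^fa_k$, where $f(0)=0$ and the $a_k$ are constant covectors with $\sum|a_k|^2=1$.

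By (12), $a_k=y_ka_{n-1}$. So $u_k=y_k\ell$ for $k\ge1$, and the identity $\mathbf y\cdot\mathbf u=s^2\ell$ gives $u_0=y_0\ell$. Thus $f=yf_{n-1}$, and $\partial(e^{-f})=-ya_{n-1}$ is a nonzero constant. After a rigid motion and a fixed dilation, we may take $e^{-f}=\zeta_1$. Then
$$F_k=\zeta_1^{-\kappa_k}B_k,\qquad\kappa_k=y_k/y,\qquad Rm\to c/|\zeta_1|,\tag{13}$$
with constant $B_k\ne0$.

Wherever (13) holds, $\Theta_j-\max\Theta_j\to0$. So Steps 2 and 3 apply there, and give rigid charts of radius comparable to $|\zeta_1|$. Formula (13) persists on them by analytic continuation. Therefore the $g_j$ continue to an exhaustion of the universal cover of $\mathbb H\setminus\{\zeta_1=0\}$. Writing $\zeta_1=e^\xi$, this cover is $\partial D_\infty$.

Put $\kappa=\kappa_1$. By (9), $0<\kappa\le1$. The limit form $F_1$ is closed, so $B_1$ is a constant vector times $d\zeta_1$. Integrating, we find affine functions $l_j$ on $\mathbb C^n$ such that
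$$l_j\circ g_j\to\begin{cases}e^{(1-\kappa)\xi},&\kappa<1,\\ \xi,&\kappa=1.\end{cases}\tag{14}$$

## 7. Constructing the model

**Local injectivity.** We claim that, for a fixed $c>0$, the map $g_j$ is eventually injective on the Heisenberg ball of radius $c|\zeta_1|$ about any given point.

Rotate the coordinates $z$ according to a singular value decomposition of $(E_k(z_l\circ g_j))$ at the base point. By (13), suitable constant multiples of $g_j^*(dz_1\wedge\dots\wedge dz_k)$ converge to $\zeta_1^{-\kappa_k}d\beta_1\wedge\dots\wedge d\beta_k$, where the $\beta_k$ are unitary linear coordinates in $\zeta$. The scalar factors are almost constant on the ball.

Take two nearby points with the same image. Suppose they lie on a graph of small slope over the variables $(\beta_k,\dots,\beta_{n-1},t)$, on which $z_1,\dots,z_{k-1}$ are constant. On that graph, a constant multiple of $dz_k$ is close to $d\beta_k$, and the tangent planes of the level sets of $z_k$ converge to $\ker d\beta_k$. The inverse function theorem places both points on such a graph for $k+1$, over a neighborhood smaller by a fixed factor. By induction they lie on one short orbit of $\tilde T$. The function $\operatorname{Re}w$ is strictly increasing on that orbit, so the points coincide.

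**Identifications.** Suppose $g_j$ identifies two points in a fixed compact set. The transition maps $\gamma_j$ subconverge to a rigid motion $\gamma$. It preserves the limit of $\ell$, hence $|\zeta_1|$. So it acts on $\partial D_\infty$ by
$$\gamma(\xi,\zeta',t)=(\xi+i\vartheta,\gamma'(\zeta',t)).$$
By unique continuation, $g_j\circ\gamma_j=g_j$ on each compact set for large $j$.

If $\vartheta=0$, the displacement of $\gamma$ is smaller than $c|\zeta_1|$ at points with $|\zeta_1|$ large. Local injectivity then gives $\gamma_j=\mathrm{id}$. Thus $\vartheta$ determines $\gamma_j$ for large $j$. By (14), $\vartheta=0$ if $\kappa=1$, and $(1-\kappa)\vartheta\in2\pi\mathbb Z$ otherwise. After passing to a diagonal subsequence, all identifications on compact sets are therefore given by powers of a single sequence $\gamma_j$.

Choose a point of $\mathbb H\cap\{\zeta_1=0\}$ that is fixed by no nonidentity power of $\gamma'$. Compose $g_j$ with Heisenberg dilations about this point, with factors tending to zero sufficiently slowly. Rigidity and (14) persist after renormalizing $R_j$ and $l_j$. The only identifications that remain on compact sets come from powers with $\gamma'=\mathrm{id}$. So one of the following holds.

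- **(A)** The maps $g_j$ are eventually injective on each compact set.
- **(B)** Their identifications are generated by a sequence $\gamma_j$ converging to $\xi\mapsto\xi+2\pi ia$, where $a=d/(1-\kappa)>1$ and $d$ is a positive integer.

**Extension to the interior.** For small $\epsilon>0$ put $\omega'=\omega-i\xi-i\epsilon\xi^2$. In the region $\operatorname{Re}\xi>-1/(2\epsilon)$, $\operatorname{Im}\omega'<1/(4\epsilon)$, consider the slices of $D_\infty$ on which $(\zeta',\omega')$ is constant. They are bounded, their boundaries lie in $\partial D_\infty$, and they are empty for $\operatorname{Im}\omega'\ll0$.

The Cauchy transform proof of the Hartogs–Bochner theorem therefore extends CR functions from a large enough compact part of $\partial D_\infty$ to any given compact part of $\overline{D}_\infty$. The extensions obey the maximum principle.

Apply this to $g_j$ and $Y_j$. On compact subsets of $\overline{D}_\infty$ we get $Y_j\to\partial_\omega$, $g_j'Y_j=R_j^2\partial_w$, and (14), with convergence of derivatives. Each interior point is reached from a boundary point $x$ by flowing along $iY_j$ for some time $s>0$. Its image is
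$$g_j(x)+(0,iR_j^2s)\in\Omega.$$
So $g_j$ is locally biholomorphic into $\Omega$, and its interior identifications are exactly those induced from the boundary.

**The maps $\Psi_j$.** In case (A), take $\Psi_j=g_j^{-1}$ on the images of slowly growing bounded pieces of $D_\infty$. This exhibits $D_\infty$ as a model. Condition (1) holds because boundary points map to $M$.

In case (B), the function $\xi_j=(l_j\circ g_j)^{1/d}$ converges to $e^{\xi/a}$ and is $\gamma_j$-invariant. Let $\Xi=\operatorname{diag}(0,a-\lfloor a\rfloor,0,\dots,0)$. The matrix exponential is locally invertible at $2\pi i\Xi$, so $\gamma_j$ is represented by $\exp(2\pi i\Xi_j)$ with $\Xi_j\to\Xi$. The projective point $[\xi_j^{-\Xi_j}\hat x]$ is then $\gamma_j$-invariant. Let $(\zeta_j',\omega_j)$ be its last $n-1$ affine coordinates.

The invariant maps $(\xi_j,\zeta_j',\omega_j)$ converge in $C^1$, up to the boundary, to the covering map
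$$(e^{\xi/a},\zeta',\omega):D_\infty\to D_a\setminus\{\xi=0\}.$$
The deck group of this covering is generated by $\lim\gamma_j$. So on compact sets these maps eventually have the same fibers as $g_j$. They descend to injective holomorphic maps $\Psi_j$, which exhibit $D_a$ as a model with $\Sigma=\{\xi=0\}$.

This proves Theorem 2 under $(*)$, and hence for all $n\ge3$.

## 8. The remaining case in $\mathbb C^2$

Let $n=2$, and suppose $(*)$ fails. Center the patch at the endpoint $x_*$ of the arc in Lemma 6(a). The auxiliary notation in this section is new. Write
$$L=\partial_z+A\partial_u,\qquad[\bar L,L]=i\nu\partial_u,\qquad\chi=\log\nu.$$
Then $\nu$ is a smooth positive multiple of $\lambda$. Let $X^J$ denote a word in $L,\bar L$.

By (8) and the failure of $(*)$, $|L\chi|\le\lambda^{-o(1)}$. So for any $\epsilon>0$, $\lambda$ changes by a bounded factor along horizontal curves of Euclidean length $\lambda^\epsilon$. Glaeser's inequality and repeated use of (1) along such curves give
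$$|X^J\chi|\le\lambda^{-o(1)},\qquad|X^J\nu_u|\le\lambda^{1/2-o(1)}.\tag{15}$$
Write $F\sim0$ if $F$ and all its horizontal derivatives are $O(\lambda^{1/2-o(1)})$. By (15), $[\bar L,L]F\sim0$ whenever $F$ is a polynomial in the $X^J\chi$, $|J|\ge1$, with smooth coefficients.

**An almost conserved quantity.** Put $p=Lw$, $\mu=\bar Lp=i\nu w_u$, $a=L\log\bar\mu$ and $\gamma=p_u/w_u$. Since $\bar Lw_u=-\bar A_uw_u$, the fields $\bar L$ and $w_u^{-1}\partial_u$ commute. Direct calculation gives
$$\gamma=L\log(\mu/\bar\mu),\qquad\bar L\gamma=\mu_u/w_u\sim0,\qquad\mu^{-1}\bar LLp=a+2\gamma.$$
The first two identities show that $k=\bar La$ is real.

Apply $L$ to $\rho_z+p\rho_w=0$ and use (5). This shows that $Lp$ is a cubic polynomial in $p$ with CR coefficients, which is the classical Tresse–Cartan condition. So $(\mu^{-1}\bar L)^4Lp=0$. With $v=(\bar L-\bar a)k$, this gives
$$(\bar L-2\bar a)v\sim0.\tag{16}$$
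Set $I=(L-a)v-k^2/2$. Then $\bar I-I=[\bar L,L]k\sim0$. Commuting derivatives and using (16),
$$(\bar L-2\bar a)(L-a)v\sim kv=(\bar L-2\bar a)(k^2/2).$$
Hence, for $X=L$ and $X=\bar L$,
$$|X(I/\nu^2)|\le C|I/\nu^2|+\lambda^{-3/2-o(1)}.\tag{17}$$

**Selection.** For large $N$, follow the arc toward $x_*$, starting at its last point $q_0$ with $\ell=N$. Consider horizontal curves from $q_0$ of bounded Euclidean length on which $N\le\ell\le1.2N$. By (15), (17) and Gronwall's inequality, $|I/\nu^2|\le e^{2N+o(N)}$ along them. So $I\to0$ at their points with $\ell\ge1.1N$.

Put $\mathfrak m=\max_{1\le|J|\le3}|X^J\chi|^{1/|J|}$. By the mean value theorem, before the arc first reaches $\ell=1.16N$ it has a point with $\ell\ge1.14N$ and $\mathfrak m\ge cN$.

Start there and fix a large $C_1$. Whenever $\mathfrak m$ doubles along a horizontal curve of Euclidean length at most $C_1/\mathfrak m$, move to the first point where it doubles. Each move changes $\ell$ by $O(C_1)$. By (15) there are only $o(N)$ moves, and their total length is $O(C_1/N)$.

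Let $C_1\to\infty$ slowly with $N$. We obtain points $q_N\to x_*$ and radii $r_N=1/\mathfrak m(q_N)\to0$ such that $\mathfrak m\le2/r_N$ and $I\to0$ within horizontal distance $Cr_N$ of $q_N$, for every fixed $C$.

**The limit equation.** Put $X_1=L+\bar L$, $X_2=i(L-\bar L)$ and $\delta=r_N^2\nu(q_N)$. For $\zeta=x+iy$ let
$$\sigma(\zeta)=\exp(r_NxX_1)\exp(r_NyX_2)\,q_N.$$
Then $\sigma_x=r_NX_1$ and $\sigma_y=r_NX_2+\delta B\partial_u$, where
$$B(0,y)=0,\qquad B_x=2\nu(\sigma)/\nu(q_N)+O(r_N)B.\tag{18}$$
So $B$ is locally bounded. By (15), $\partial_\zeta$ acts on the functions $r_N^{|J|}X^J\chi\circ\sigma$ as $r_NL$, up to $o(1)$.

Equation (16), its conjugate, and $I\to0$ bound all rescaled fourth derivatives of $\chi$ that involve both $L$ and $\bar L$. Thus each rescaled third derivative has bounded $\partial_\zeta$- or $\partial_{\bar\zeta}$-derivative, and so these functions are equicontinuous. It follows that $\chi\circ\sigma-\chi(q_N)$ converges, together with these derivatives, to a nonconstant $C^3$ function on $\mathbb C$ with bounded gradient. Call it $\chi$ again.

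Put $K=e^{-\chi}\chi_{\zeta\bar\zeta}$. The limit equations say that
$$W=e^{-\chi}K_{\bar\zeta}\ \text{ is holomorphic},\qquad K_{\zeta\bar\zeta}=e^\chi K^2/2.$$
So $\chi$ is smooth, and the real function $WK_\zeta-K^3/6$ is constant. Write $e^{-\chi}|K_\zeta|^2=(K^3-K_0^3)/6$, so that $K\ge K_0$.

The positive function $\int_K^\infty6\,dt/(t^3-K_0^3)$ has $\zeta$-derivative $-1/W$ where $K>K_0$, so it is harmonic there. It tends to $+\infty$ as $K\to K_0$. Its truncations are positive superharmonic functions on $\mathbb C$, hence constant. So $K$ is constant, and the second equation gives $K=0$. Thus $\chi$ is harmonic with bounded gradient, and
$$\chi=2\operatorname{Re}(c\zeta),\qquad c\ne0.$$

**The model.** By (18), $B\to B_\infty$ with $\partial_xB_\infty=2e^\chi$. Since $\bar Lw=0$,
$$\partial_{\bar\zeta}(w\circ\sigma)=\tfrac i2\delta Bw_u,\qquad w_u\to1.$$
Choose $G$ on $\mathbb C$ with $G_{\bar\zeta}=\frac i2B_\infty$. Then $(\operatorname{Im}G)_{\zeta\bar\zeta}=e^\chi/2$. After adding an entire function, we have $2\operatorname{Im}G=|e^{c\zeta}/c|^2$.

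The Cauchy transform gives holomorphic functions $\pi_N$, on discs exhausting $\mathbb C$, with $w\circ\sigma=\pi_N+\delta(G+o(1))$. Moving from $\sigma(\zeta)$ by $\delta t$ in the variable $u$ adds $\delta(t+o(1))$ to $w$. So in the coordinates
$$\zeta=\frac{z-z(q_N)}{r_N},\qquad\omega=\frac{w-\pi_N(\zeta)}{\delta},$$
the boundary $M$ converges locally uniformly, as a graph, to the boundary of $\{2\operatorname{Im}\omega>|e^{c\zeta}/c|^2\}$. This domain is affinely equivalent to $D_\infty$, which is therefore a model of $\Omega$.

This completes the proofs of Theorems 2 and 1. ∎
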